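\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ot}{\otimes}
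\newcommand{\sub}{\subset}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}

\numberwithin{equation}{section}

\title{Lefschetz theorems for the boundary of the moduli of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that formal constructions near the boundary of the moduli stack $\ov{\MM}_{g,n}$ of complex stable curves
are automatically algebraic. If $\dim\ov{\MM}_{g,n}\ge 3$, then every vector bundle on the formal neighborhood of the boundary
comes from a unique reflexive sheaf on $\ov{\MM}_{g,n}$, although for $g\ge 3$ the boundary supports no ample divisor.
For sections and for line bundles much smaller neighborhoods suffice: those of the one-dimensional and of the two-dimensional
strata, respectively. This is a coherent form of Grothendieck's two-level principle.
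In particular, formal power series in the plumbing parameters that satisfy crossing symmetry and genus one modularity
order by order always converge, and they define a global section in any genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ov{\MM}=\ov{\MM}_{g,n}$ be the stack of stable $n$-pointed curves of genus $g$ over $\C$, let $N=3g-3+n$ be its dimension,
and let $\De\sub\ov{\MM}$ be the boundary divisor. The formal neighborhood of $\De$ is a place where one can compute.
The extended clutching construction of Polishchuk \cite{P} parametrizes it by curves of smaller complexity and a gluing parameter $q$,
and turns sections of vector bundles into power series in $q$. We study the passage in the opposite direction:
which objects on this formal neighborhood come from $\ov{\MM}$?

If $\De$ supported an ample divisor, the answer would be given by Grothendieck's Lefschetz theorems \cite{SGA2}.
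For $g\ge 3$ it does not. Indeed, $\MM_g$ contains complete curves, and the map from $\ov{\MM}_g$ to the Satake compactification contracts
every boundary component. We show that the conclusions of these theorems hold nevertheless.

\begin{theorem}\label{alg-thm}
Assume that $N\ge 3$. Then completion along $\De$ is an equivalence from the category of reflexive coherent sheaves on $\ov{\MM}$
that are locally free at the points of $\De$ to the category of vector bundles on the formal neighborhood of $\De$.
\end{theorem}

Our second result replaces $\De$ by a curve or a surface, whatever the genus.
Let $\Si_r\sub\ov{\MM}$ be the union of the strata of dimension $\le r$, that is, the locus of curves with at least $N-r$ nodes.
We denote its formal neighborhood by $\wh{\Si}_r$. Thus $\Si_1$ is the union of the F-curves, each of which is an image of
$\ov{\MM}_{0,4}$ or of $\ov{\MM}_{1,1}$.

\begin{theorem}\label{level-thm}
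Let $E$ be a vector bundle on $\ov{\MM}$.

\noindent
(i) The restriction map $H^0(\ov{\MM},E)\to H^0(\wh{\Si}_1,E)$ is bijective. Furthermore, every formal meromorphic function
on the completion of the coarse moduli space along the image of $\Si_1$ is rational.

\noindent
(ii) The map $H^i(\ov{\MM},E)\to H^i(\wh{\Si}_2,E)$ is bijective for $i\le 1$ and injective for $i=2$.

\noindent
(iii) The map $\Pic(\ov{\MM})\to \Pic(\wh{\Si}_2)$ is bijective.
\end{theorem}

Grothendieck's two-level principle \cite{Esq} says that the Teichm\"uller groupoids have generators in modular dimension one
and relations in modular dimension two; see \cite{MS}, \cite{BK}, \cite{HLS}. This is a statement about local systems.
Theorem \ref{level-thm} says that the same two levels control all line bundles and their sections, with no connection present.
By contrast, the degrees of a line bundle on the F-curves do not decide whether it is nef \cite{Fconj}.

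As an application, we obtain a convergence theorem for sewing series (Corollary \ref{sewing-cor}).
Suppose that a formal power series in the $N$ gluing parameters is given at each maximally degenerate curve,
and that these series match along the F-curves, order by order in the transversal parameters.
Then they converge, and they are the expansions of one global section. For powers of the Hodge line bundle this means that
formal Teichm\"uller modular forms are modular. The analogous theorem for Siegel modular forms is due to Bruinier and Raum \cite{BR},
and Fan \cite{Fan} related that theorem to cohomological dimension and to formal meromorphic functions.
For series that come from suitable vertex algebras, convergence is known by other methods (see \cite{Gui}, \cite{CC}).
In our statement the series need not have any such origin.

Both theorems rest on one geometric observation. A general curve of genus $g$ is a cover of $\PP^1$ of degree $\lfloor (g+3)/2\rfloor$.
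For $g=2$ and for $g\ge 4$, a smooth genus $g$ cover of at most this degree has at least six branch points. Hence, in the space of admissible covers,
everything that lies over the two-dimensional strata of $\ov{M}_{0,b}$ maps to $\De$.
These strata form a set-theoretic complete intersection, so Grothendieck's theory applies to them, and we then transport its conclusions to $\ov{\MM}$.

Covers of $\PP^1$ were used to study the convexity of $\MM_g$ by Diaz \cite{Diaz} and Looijenga \cite{L2}, and the use of affine strata to
bound cohomological dimension follows Roth and Vakil \cite{RV}. Parts (i) and (ii) of Theorem \ref{level-thm} need only the bound $3g-6$
for the coherent cohomological dimension of $M_g$. Looijenga predicted the much stronger bound $g-2$
(see \cite{FP} for $g\le 5$, and \cite{Mon} for a bound in Dolbeault cohomology). We prove the weaker bound directly.
One natural statement is not proved here: we do not know whether, for all $g$, bundles of higher rank on $\wh{\Si}_2$ are algebraic.

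Here is the plan. Sec.\ \ref{formal-sec} contains general lemmas on formal neighborhoods. In Sec.\ \ref{ci-sec} we construct the complete intersection.
Theorems \ref{alg-thm} and \ref{level-thm} are proved in Sec.\ \ref{proofs-sec}, and Sec.\ \ref{sewing-sec} gives the application to
expansions in the gluing parameters.

\section{Formal bundles and cohomological dimension}\label{formal-sec}

\subsection{Conventions}

We write $\ov{M}_{g,n}$ and $M_{g,n}$ for the coarse spaces.
There is a finite surjective morphism
$$T\to\ov{\MM}$$
from a smooth connected projective variety, and for $n=0$ it can be chosen \'etale over $\MM_g$ (see \cite{L1}, \cite{BP}).
We fix such a cover. It is flat, and the trace makes every coherent sheaf on $\ov{\MM}$ a direct summand of the push-forward of its pull-back.
In particular, every coherent sheaf on $\ov{\MM}$ is a quotient of a vector bundle.

In this section $X$ denotes either $\ov{\MM}$ or a normal Cohen--Macaulay projective variety, and $e=\dim X$.
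For a closed subset $Z\sub X$ we write $Z^{(m)}$ for the infinitesimal neighborhoods of $Z$ and $\wh{X}_Z$ for the formal neighborhood.
A {\it formal bundle along $Z$} is a compatible system $\EE=(\EE_m)$ of vector bundles on the $Z^{(m)}$, and
$H^i(\wh{X}_Z,\EE)=\varprojlim H^i(Z^{(m)},\EE_m)$.
The completion $F\mapsto\wh{F}$ is an exact functor on coherent sheaves.
We call $\EE$ {\it algebraizable} if $\EE\simeq\wh{F}$ for a coherent sheaf $F$ on $X$.
Such an $F$ is locally free near $Z$, so we can replace it by its double dual and assume that it is reflexive.
Note that a reflexive sheaf $F$ is the kernel of a map of vector bundles: dualize a presentation of $F^\vee$.

\subsection{Cohomological dimension}

For a quasi-projective scheme $U$, let $\cd U$ be the largest $i$ such that $H^i(U,F)\neq 0$ for some coherent
(equivalently, quasi-coherent) sheaf $F$. It depends only on $U_{\rm red}$, and a union of $c+1$ affine open sets has $\cd\le c$.
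The following facts are standard.

\begin{lemma}\label{cd-lem}
Let $f:V\to U$ be a morphism of quasi-projective schemes.

\noindent
(i) If $f$ is affine, then $\cd V\le\cd U$. If $f$ is proper with fibers of dimension $\le a$, then $\cd V\le \cd U+a$.

\noindent
(ii) If $f$ is proper and surjective, then $\cd U\le \cd V$.

\noindent
(iii) If a closed subset $Z\sub U$ is \'etale locally the zero set of $c$ functions, then
$$\cd U\le\max(\cd(U\setminus Z),\ \cd Z+c).$$
\end{lemma}

\begin{proof}
(i) This follows from the Leray spectral sequence.

\noindent
(ii) Suppose that $i=\cd U>\cd V$. The functor $H^i(U,\cdot)$ is right exact. Choose a coherent $F$ with $H^i(F)\ne 0$ and with minimal support.
Passing to a subquotient, we can assume that $F$ is a sheaf on an integral closed subscheme $W$.
For $m\gg 0$ the sheaf $\OO_{f^{-1}W}(m)$ has no higher direct images, and $G=f_*\OO_{f^{-1}W}(m)$ has positive rank on $W$.
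For a sufficiently ample line bundle $L$ there is a generically surjective map $(G\ot L^{-1})^{\oplus k}\to F$.
Its source has $H^i=0$ by the projection formula, and its cokernel has $H^i=0$ by minimality. Hence $H^i(F)=0$, a contradiction.

\noindent
(iii) The local cohomology sheaves $\HH^j_Z(F)$ vanish for $j>c$, and they are unions of coherent sheaves supported on $Z$.
Thus $H^i_Z(U,F)=0$ for $i>\cd Z+c$, and we apply the exact sequence of cohomology with supports.
\end{proof}

We will often use (i) for the complement of an effective $\Q$-Cartier divisor, whose inclusion is an affine morphism.
For a locally closed substack of $\ov{\MM}$, by $\cd$ we mean that of its coarse space.
By (i) and (ii), this is also the $\cd$ of its preimage in $T$.

The next lemma is Hartshorne's formal duality argument \cite[ch.\ III, Sec.\ 3]{H}. We need it also for nonreduced divisors.

\begin{lemma}\label{dual-lem}
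Let $W$ be either $X$ or an effective Cartier divisor in $X$, and put $w=\dim W$.
Let $Z\sub W$ be a closed subset with $\cd(W\setminus Z)\le w-r-1$. Then for every vector bundle $E$ on $W$ the map
$H^i(W,E)\to H^i(\wh{W}_Z,E)$ is bijective for $i<r$ and injective for $i=r$.
\end{lemma}

\begin{proof}
When $X=\ov{\MM}$, our map is a direct summand of the corresponding map for $W\times_X T$.
So we can assume that $W$ is a projective Cohen--Macaulay scheme of pure dimension $w$. Let $I$ be the ideal of $Z$. By Serre duality,
\begin{equation}\label{dual-eq}
\varinjlim_m H^i(W,I^mE)^*\simeq\varinjlim_m \Ext^{w-i}(I^m,E^\vee\ot\om_W)\simeq H^{w-i}(W\setminus Z,E^\vee\ot\om_W).
\end{equation}
Hence $\varprojlim H^i(W,I^mE)=0$ for $i\le r$. It remains to take the limit of the cohomology sequences of
$0\to I^mE\to E\to E/I^mE\to 0$. The limit is exact because all the terms are finite-dimensional.
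\end{proof}

\subsection{Algebraization}

\begin{lemma}\label{quot-lem}
Let $Z\sub X$ be a closed subset with $\cd(X\setminus Z)\le e-2$.

\noindent
(i) Completion along $Z$ is fully faithful on reflexive sheaves.

\noindent
(ii) If every formal bundle along $Z$ is a quotient of the completion of a coherent sheaf, then every formal bundle along $Z$ is algebraizable.
\end{lemma}

\begin{proof}
(i) If $F$ and $F'$ are reflexive, then so is $\HH om(F,F')$. Write it as the kernel of a map of vector bundles and apply Lemma \ref{dual-lem} with $r=1$.

\noindent
(ii) Given $\EE$, there is a surjection $\wh{P}_0\to\EE$ with $P_0$ a vector bundle on $X$. Its kernel is a formal bundle, so in the same way we get a presentation
$\wh{P}_1\to\wh{P}_0\to\EE\to 0$. By (i), the first arrow comes from a map $P_1\to P_0$. Its cokernel algebraizes $\EE$.
\end{proof}

Algebraizability does not in general pass from a closed subset to a larger one. It does when the larger one is a divisor and the cohomological dimension is small enough.

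\begin{lemma}\label{spread-lem}
Let $D\sub X$ be an effective Cartier divisor, and let $Z\sub D$ be a closed subset with $\cd(X\setminus Z)\le e-3$.
If every formal bundle along $Z$ is algebraizable, then so is every formal bundle along $D$.
\end{lemma}

\begin{proof}
By Lemma \ref{cd-lem}(i), both $D\setminus Z$ and $X\setminus D$ have $\cd\le e-3$.
For a formal bundle $\FF$ along $D$, apply Lemma \ref{dual-lem} with $W=D^{(m)}$, $E=\FF_m$ and $r=1$, and take the limit over $m$. We get
$H^0(\wh{X}_D,\FF)\simeq H^0(\wh{X}_Z,\FF)$.
Therefore, restriction of formal bundles from $\wh{X}_D$ to $\wh{X}_Z$ is fully faithful.

Now let $\EE$ be a formal bundle along $D$. Choose a reflexive sheaf $F$ on $X$ and an isomorphism of $F$ with $\EE$ over $\wh{X}_Z$.
Choose also exact sequences
$$P_1\to P_0\to F\to 0,\qquad 0\to F\to Q_0\to Q_1$$
in which the $P_i$ and $Q_i$ are vector bundles. Over $\wh{X}_Z$ we have maps $P_0\to\EE\to Q_0$ whose compositions with
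$P_1\to P_0$ and with $Q_0\to Q_1$ vanish. By full faithfulness, they extend to $\wh{X}_D$ and these compositions still vanish.
So on $\wh{X}_D$ we obtain maps $\alpha:\wh{F}\to\EE$ and $\beta:\EE\to\wh{F}$.
The endomorphism $\alpha\beta$ of $\EE$ is the identity over $\wh{X}_Z$, and hence over $\wh{X}_D$.
Thus $\alpha$ is surjective. Since $\EE$ was arbitrary, Lemma \ref{quot-lem}(ii) applies to $D$.
\end{proof}

By a {\it complete intersection surface} in a smooth projective variety $P$ we mean a closed subset of pure dimension two
which is the common zero set of $\dim P-2$ sections of an ample line bundle.
We will use the following theorem of Grothendieck, in the form proved in \cite[ch.\ IV, Thm.\ 1.5]{H}.

\begin{theorem}\label{Gr-thm}
Every formal bundle along a complete intersection surface in a smooth projective variety is algebraizable.
\end{theorem}

\section{A complete intersection inside the boundary}\label{ci-sec}

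\subsection{Genus zero and one}

The class $\kappa=12\la-\de+\sum\psi_i$ is ample on $\ov{M}_{g,n}$ (see \cite{Cor}), and its pull-back under a clutching morphism is the sum of the classes
$\kappa$ of the factors. In genus $0$ and $1$, respectively, one has in the rational Picard group
\begin{equation}\label{kappa-eq}
\kappa=\sum_{\{I,I^c\}}\frac{(|I|-1)(|I^c|-1)}{n-1}\,\de_{I},\qquad
\kappa=\frac{n}{12}\,\de_{\rm irr}+\sum_{|I|\ge 2}(|I|-1)\,\de_{0,I}
\end{equation}
(see \cite[Sec.\ 2]{AC}). Every boundary component occurs with a positive coefficient.
So for $g\le 1$ the boundary is the support of an ample divisor, and $M_{g,n}$ is affine.

\begin{lemma}\label{g0-lem}
For $b\ge 6$, the subset $\Si_2\sub\ov{M}_{0,b}$ is a complete intersection surface.
\end{lemma}

\begin{proof}
Fix $r$ with $3\le r\le b-3$. An irreducible component $B$ of $\Si_r$ is a product of spaces $\ov{M}_{0,k}$.
By \eqref{kappa-eq}, some multiple of $\kappa|_B$ has a section with zero set $B\cap\Si_{r-1}$.
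The other components of $\Si_r$ meet $B$ inside this zero set, so a high power of the section extends by zero to $\Si_r$.
Take such extensions of one common degree and add them over all $B$. The sum has zero set $\Si_{r-1}$.
Since $\kappa$ is ample, a power of the sum lifts to a section $s_r$ on $\ov{M}_{0,b}$. Thus
$$\Si_r\cap\{s_r=0\}=\Si_{r-1}.$$
Hence $\Si_2$ is the common zero set of the $b-5$ sections $s_3,\ldots,s_{b-3}$, which we can raise to powers of the same degree.
\end{proof}

\subsection{Covers of minimal degree}

\begin{prop}\label{ci-prop}
Assume that either $g\ge 2$ and $n=0$, or $g\le 1$ and $N\ge 3$. Then there are morphisms
$$P\xleftarrow{\ p\ } Y\xrightarrow{\ f\ }\ov{\MM}$$
and a complete intersection surface $S\sub P$ with the following properties: $P$ is a smooth projective variety,
$Y$ is a normal Cohen--Macaulay projective variety, $p$ is finite and flat, $f$ is surjective, and
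$$f(p^{-1}(S))\sub\De.$$
\end{prop}

\begin{proof}
{\bf Case 1}: $g\le 1$. Take $P=Y=T$. The preimage of $\De$ is the support of an ample divisor, and we intersect it with $N-3$ general
members of a large multiple of this divisor.

\noindent
{\bf Case 2}: $g=3$. Again take $P=Y=T$. Let $\ov{\HH}\sub\ov{\MM}_3$ be the closure of the hyperelliptic locus.
Its class is $9\la-\de_0-3\de_1$. In terms of the boundary classes $\xi_0,\xi_1,\de_1$ of $\ov{\HH}$ one has
$28\la|_{\ov{\HH}}=3\xi_0+8\xi_1+8\de_1$ and $\de|_{\ov{\HH}}=\xi_0+2\xi_1+\de_1$ (see \cite{HM}, \cite{CH}). Therefore,
$$3\kappa=4[\ov{\HH}]+\de_0+9\de_1,\qquad 7\kappa|_{\ov{\HH}}=2\xi_0+10\xi_1+17\de_1.$$
Let $H_T$ and $\De_T$ be the preimages of $\ov{\HH}$ and $\De$ in $T$.
The first relation gives a section $s_1$ of a multiple of $\kappa$ on $T$ with zero set $H_T\cup\De_T$.
The second gives a section over $H_T$ with zero set $H_T\cap \De_T$. A high power of the latter lifts to $T$, and a general lift $s_2$
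does not vanish on any component of $\De_T$. Then $\{s_1=s_2=0\}$ has pure dimension four and lies in $\De_T$.
Two more general sections cut out the required surface.

\noindent
{\bf Case 3}: $g=2$ or $g\ge 4$. Set
$$d=\lfloor (g+3)/2\rfloor,\qquad b=2g-2+2d,\qquad P=\ov{M}_{0,b},$$
and let $S\sub P$ be the union of the strata of dimension $\le 2$. By Lemma \ref{g0-lem}, it is a complete intersection surface.

Let $\HH_d$ be the stack of connected simply branched covers of degree $d$ of a smooth rational curve, with $b$ ordered branch points.
It is proper and \'etale over $M_{0,b}$. The morphism $\HH_d\to\MM_g$ is representable, and it is dominant because $2d\ge g+2$ (see \cite[ch.\ XXI]{ACG}).
Hence $\HH_d\times_{\ov{\MM}_g}T$ is a finite \'etale scheme over $M_{0,b}$. Let $Y^\circ$ be one of its connected components that dominates $T$,
and let $p:Y\to P$ be the normalization of $P$ in $Y^\circ$. The boundary of $P$ has normal crossings, so by Abhyankar's lemma $Y$ has quotient singularities.
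Thus $Y$ is Cohen--Macaulay and $p$ is flat.

The coarse space $\ov{H}_d$ of admissible covers is finite over $P$, and taking the stable model of the source defines a morphism
$\ov{H}_d\to \ov{M}_g$ (see \cite[Sec.\ 4]{HM}). So $\ov{H}_d\times_{\ov{M}_g}T$ is finite over $P$,
and the $P$-morphism from $Y^\circ$ to this scheme extends to the normalization $Y$. This gives a surjective morphism $f:Y\to T\to\ov{\MM}_g$.
For each $y\in Y$, the curve $f(y)$ is the stable model of an admissible cover of degree $d$ of the curve $p(y)$.

Suppose that $f(y)$ is smooth. Then this cover has a component of geometric genus $g$. It maps with some degree $a$, where $2\le a\le d$,
onto a component of $p(y)$. Let $k$ be the number of marked points and nodes on the latter component. The map is unramified away from these points,
so the Riemann--Hurwitz formula gives $2g-2+2a\le k(a-1)$. Hence
$$k\ge 2+\frac{2g}{a-1}\ge 2+\frac{2g}{d-1}.$$
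The right-hand side equals $6$ for even $g$. For odd $g$ it equals $2+4g/(g+1)$, which exceeds $5$ when $g\ge 5$. So $k\ge 6$.
On the other hand, each component of a curve in $S$ has at most five special points. Therefore, $p(y)\notin S$.
\end{proof}

\subsection{The complements of the small strata}

\begin{cor}\label{Mg-cor}
For $g\ge 2$ one has $\cd M_g\le 3g-6$.
\end{cor}

\begin{proof}
We use Proposition \ref{ci-prop} with $N=3g-3$. Put $e=\dim Y$. The subset $p^{-1}(S)$ is the common zero set of sections $s_1,\ldots,s_{e-2}$
of an ample line bundle on $Y$. Every fiber of $Y\to\ov{M}_g$ is projective of dimension at least $e-N$.
Hence $Y'=\{s_1=\ldots=s_{e-N}=0\}$ still maps onto $\ov{M}_g$.
The preimage of $M_g$ in $Y'$ is covered by the $N-2$ open subsets on which one of the remaining sections is nonzero.
Each of them is affine, being the complement of a locally principal closed subscheme in an affine scheme.
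So this preimage has $\cd\le N-3$, and we apply Lemma \ref{cd-lem}(ii).
\end{proof}

\begin{prop}\label{skeleton-prop}
For all $(g,n)$ and all $r\le 2$ with $r<N$, one has $\cd(\ov{\MM}\setminus\Si_r)\le N-r-1$.
\end{prop}

\begin{proof}
An open stratum $U$ of dimension $s$ is a finite quotient of a product $\prod_v M_{g_v,n_v}$. If all $g_v\le 1$, then $U$ is affine.
Suppose that $h=g_v\ge 2$ for some $v$. The morphism $\prod_v\ov{M}_{g_v,n_v}\to\ov{M}_h$ is proper with fibers of dimension $s-(3h-3)$,
and $\prod_v M_{g_v,n_v}$ is the complement of a $\Q$-Cartier divisor in the preimage of $M_h$.
By Corollary \ref{Mg-cor} and Lemma \ref{cd-lem}, we get $\cd U\le s-3$. Thus, in both cases, for $s>r$ we have
$$\cd U+(N-s)\le N-\min(s,3)\le N-r-1.$$
The preimage of $U$ in $T$ is \'etale locally the zero set of $N-s$ functions.
Starting with the preimage of $\MM_{g,n}$, we add the preimages of the strata of dimensions $N-1,\ldots,r+1$ in turn, applying Lemma \ref{cd-lem}(iii) at each step.
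\end{proof}

\section{From formal neighborhoods to the moduli stack}\label{proofs-sec}

\subsection{Bundles along the boundary}

\begin{proof}[Proof of Theorem \ref{alg-thm}]
By the proof of Proposition \ref{skeleton-prop}, we have $\cd\MM_{g,n}\le N-3$. So our functor is fully faithful by Lemma \ref{quot-lem}(i).
We have to show that every formal bundle along $\De$ is algebraizable.
In the first two steps $(g,n)$ is as in Proposition \ref{ci-prop}, and we set $Z=p^{-1}(S)$, $D=f^{-1}(\De)$, $e=\dim Y$.

\noindent
{\bf Step 1}. {\it Every formal bundle along $D\sub Y$ is algebraizable.}
The set $Y\setminus Z$ is a union of $e-2$ affine open sets, so $\cd(Y\setminus Z)\le e-3$.
Let $\FF$ be a formal bundle along $Z$. Since $p$ is finite and flat, $p_*\FF$ is a formal bundle along $S$. It is algebraizable by Theorem \ref{Gr-thm},
and $\FF$ is a quotient of $p^*p_*\FF$. By Lemma \ref{quot-lem}(ii), all formal bundles along $Z$ are algebraizable.
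Since $Z$ is contained in the Cartier divisor $D$, the claim follows from Lemma \ref{spread-lem}.

\noindent
{\bf Step 2}. {\it Descent to $\ov{\MM}$.}
Let $\EE$ be a formal bundle along $\De$, and let $\wh{f}$ be the morphism of formal neighborhoods of $D$ and $\De$ induced by $f$.
By Step 1, $\wh{f}^*\EE\simeq\wh{F}$ for a coherent sheaf $F$ on $Y$.
The comparison theorem for proper morphisms \cite[Thm.\ 4.1.5]{EGA3}, applied in \'etale charts, and the projection formula give
$$\wh{f_*F}\simeq \wh{f}_*\wh{f}^*\EE\simeq\EE\ot\wh{f_*\OO_Y}.$$
The algebra $f_*\OO_Y$ is finite and torsion free over the normal stack $\ov{\MM}$, so the normalized trace splits off $\OO_{\ov{\MM}}$ from it.
Hence $\EE$ is a quotient of $\wh{f_*F}$. By Lemma \ref{quot-lem}(ii), all formal bundles along $\De$ are algebraizable.

\noindent
{\bf Step 3}. {\it Marked points.}
It remains to treat $g\ge 2$, $n\ge 1$. The forgetful morphism $\pi:\ov{\MM}_{g,n}\to\ov{\MM}_g$ is flat and projective of relative dimension $n$.
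Let $\De'\sub\De$ be the preimage of the boundary of $\ov{\MM}_g$. By Corollary \ref{Mg-cor},
$$\cd(\ov{\MM}_{g,n}\setminus\De')\le 3g-6+n=N-3.$$
Let $\EE$ be a formal bundle along $\De'$. Choose a line bundle $L$ on $\ov{\MM}_{g,n}$ such that, on every fiber of $\pi$ over the boundary,
$\EE\ot L$ is globally generated and has no higher cohomology. By cohomology and base change, $\pi_*(\EE\ot L)$ is a formal bundle along the boundary of $\ov{\MM}_g$,
and $\EE$ is a quotient of $\pi^*\pi_*(\EE\ot L)\ot L^{-1}$. The latter is algebraizable by Step 2.
So all formal bundles along $\De'$ are algebraizable by Lemma \ref{quot-lem}(ii). Lemma \ref{spread-lem}, applied to $\De'\sub\De$, finishes the proof.
\end{proof}

\subsection{The first two levels}

To extract roots of line bundles we need a topological counterpart of Proposition \ref{skeleton-prop}.

\begin{lemma}\label{top-lem}
For every $a\ge 1$, the restriction map $H^i(\ov{\MM},\mu_a)\to H^i(\Si_2,\mu_a)$ on the \'etale cohomology of stacks is bijective for $i=1$ and injective for $i=2$.
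\end{lemma}

\begin{proof}
It suffices to show that $H^i_c(U,\mu_a)=0$ for $i\le 2$ and for each open stratum $U$ of dimension $s\ge 3$.
By Harer's theorem \cite{Harer}, the virtual cohomological dimension of the mapping class group of type $(h,k)$ is $k-3$ for $h=0$,
is $4h-4+k$ for $h,k\ge 1$, and is $4h-5$ for $k=0$. Its difference from the real dimension of $\MM_{h,k}$ equals $\dim_{\C}\MM_{h,k}$ when $h\le 1$,
and is at least $3$ when $h\ge 2$. Hence $U$ has a finite \'etale Galois cover $U'$ which is a manifold with no homology above degree $2s-3$.
By Poincar\'e duality, $H^i_c(U',\mu_a)=0$ for $i\le 2$. The Hochschild--Serre spectral sequence gives the same vanishing for $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level-thm}]
If $r\ge N$, then $\Si_r=\ov{\MM}$ and the assertions about $\wh{\Si}_r$ are trivial.
Otherwise, the assertions about cohomology in (i) and (ii) follow from Proposition \ref{skeleton-prop} and Lemma \ref{dual-lem}.

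For meromorphic functions we use a theorem of Speiser \cite[(3.2)]{Sp}: if $Z$ is a closed subset of a smooth projective variety $T$ and
$\cd(T\setminus Z)\le\dim T-2$, then every formal meromorphic function on $\wh{T}_Z$ is rational.
By Proposition \ref{skeleton-prop}, it applies to the preimage $Z$ of $\Si_1$.
Let $K$ be the function field of $\ov{M}_{g,n}$, and let $\wh{K}$ be the ring of formal meromorphic functions along the image of $\Si_1$.
By \cite[Thm.\ 2.7]{HiM}, the ring of formal meromorphic functions on $\wh{T}_Z$ is the total ring of fractions of $\C(T)\ot_K\wh{K}$.
Since it equals $\C(T)$, we get $\wh{K}=K$.

In (iii), injectivity follows from Lemma \ref{quot-lem}(i). Let $\LL$ be a line bundle on $\wh{\Si}_2$.
We will use the facts that $H^1(\ov{M}_{g,n},\Q)=0$ and that $H^2(\ov{M}_{g,n},\Q)$ is spanned by divisor classes (see \cite{AC}).

\noindent
{\bf Step 1}. {\it The numerical class.}
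The logarithmic differentials of the transition functions of $\LL$ define a class in $H^1(\wh{\Si}_2,\Omega^1_{\ov{\MM}})$.
By (ii), it comes from $H^1(\ov{\MM},\Omega^1)$, so it is a complex linear combination of Chern classes of line bundles on $\ov{\MM}$.
Pull this identity back to smooth projective curves $B\to\Si_2$. We find that the function $B\mapsto\deg_B\LL$ is a complex linear combination
of the functions $B\mapsto\deg_B L$ with $L\in\Pic(\ov{\MM})$. All these functions take integer values, so the coefficients can be chosen rational.
Thus there are $a\ge 1$ and $L\in\Pic(\ov{\MM})$ such that $\NN=\LL^a\ot\wh{L}^{-1}$ has degree zero on all curves in $\Si_2$.

\noindent
{\bf Step 2}. {\it A power of $\NN$ is trivial.}
Let $Z_m$ be the coarse space of $\Si_2^{(m)}$. These are projective schemes with the same underlying space.
After replacing $\NN$ by a power, all the stabilizers act trivially on its fibers, so it descends to a compatible system of line bundles $\NN_m$ on the $Z_m$.
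A numerically trivial line bundle on a projective scheme has an algebraically trivial power (see \cite[Thm.\ 9.6.3]{Kl}).
So, taking a further power, we can assume that $c_1(\NN_0)=0$ in $H^2(Z_0(\C),\Z)$.
By the exponential sequence and GAGA, each $\NN_m$ then comes from $H^1(Z_m,\OO)$.
These spaces are finite-dimensional, and by (ii) their inverse limit is $H^1(\ov{\MM},\OO)=0$.
Hence the map $H^1(Z_{m'},\OO)\to H^1(Z_m,\OO)$ is zero for $m'\gg m$, and every $\NN_m$ is trivial.
It follows that the image of $H^0(\NN_m)$ in $H^0(\NN_0)$ contains a nowhere vanishing section for every $m$.
By the Mittag-Leffler condition, so does the image of $\varprojlim H^0(\NN_m)$. Thus $\NN$ is trivial.

\noindent
{\bf Step 3}. {\it Roots.}
With new $a$ and $L$, we now have $\LL^a\simeq\wh{L}$. The Kummer class of $L$ in $H^2(\ov{\MM},\mu_a)$ vanishes on $\Si_2$.
By Lemma \ref{top-lem} it is zero, so $L\simeq M^a$ for a line bundle $M$.
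The line bundle $\LL\ot\wh{M}^{-1}$ is then associated with a $\mu_a$-torsor on $\wh{\Si}_2$.
Such a torsor is determined by its restriction to $\Si_2$, so it extends to $\ov{\MM}$ by Lemma \ref{top-lem}.
Hence $\LL$ comes from $\Pic(\ov{\MM})$.
\end{proof}

\begin{example}
The dimensions in both theorems cannot be lowered. Clearly, $\Si_0$ does not suffice in Theorem \ref{level-thm}(i).
On the surface $\ov{M}_{0,5}$, where $\De=\Si_1$, formula \eqref{dual-eq} shows that $H^1(\wh{\Si}_1,\OO(-\De))$ is infinite-dimensional.
Exponentiating, we get uncountably many formal line bundles along $\De$, while $\Pic(\ov{M}_{0,5})$ is countable.

There is also no third level in general. On $\ov{\MM}_{2,1}$ we have $\Si_3=\De$. By \eqref{dual-eq}, the analog of Theorem \ref{level-thm}(ii)
for $\wh{\Si}_3$ would make $M_{2,1}$ affine. But this space contains complete curves.
\end{example}

\section{Expansions in the gluing parameters}\label{sewing-sec}

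Assume that $N\ge 1$. A point of $\Si_0$ is a curve $C_\tau$ glued from three-pointed lines according to a trivalent graph $\tau$ with $N$ edges.
Choose a fractional linear coordinate at each branch of each node. Applying the extended clutching construction \cite[Sec.\ 3]{P} at every node,
we obtain the universal deformation of $C_\tau$ over $\C[\![q_1,\ldots,q_N]\!]$ (see also \cite{IN}).
It is the completion of the holomorphic plumbing family over a polydisk.
A vector bundle $E$ on $\ov{\MM}$ pulls back to a free $\C[\![q_1,\ldots,q_N]\!]$-module $E_\tau$,
and each global section of $E$ has an expansion in $E_\tau$.

The components of the normalization of $\Si_1$ are the stacks $\FF_\Ga=[\ov{\MM}_\Ga/\Aut\Ga]$, where $\Ga$ is a stable graph with $N-1$ edges
and $\ov{\MM}_\Ga$ is $\ov{\MM}_{0,4}$ or $\ov{\MM}_{1,1}$. The morphism $\FF_\Ga\to\ov{\MM}$ is unramified. \'Etale locally it is a closed embedding,
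so it has a well defined formal neighborhood $\wh{\FF}_\Ga$.
Under extended clutching, a section of $E$ on $\wh{\FF}_\Ga$ becomes a formal power series in $N-1$ gluing parameters,
with coefficients that depend algebraically on the four-pointed line or the elliptic curve. No growth condition is imposed on the coefficients.
A point of $\FF_\Ga$, together with an isomorphism of the corresponding curve with $C_\tau$, defines an expansion map
$H^0(\wh{\FF}_\Ga,E)\to E_\tau$.

\begin{definition}
A collection of formal series $F_\tau\in E_\tau$, one for each $\tau$, is {\it consistent} if for every $\Ga$ there is a section of $E$ on $\wh{\FF}_\Ga$
whose image under each of these expansion maps is the corresponding $F_\tau$.
\end{definition}

For $\ov{\MM}_{0,4}$ this is the crossing symmetry of \cite{MS}, and for $\ov{\MM}_{1,1}$ it is modularity in genus one,
both imposed order by order in the remaining parameters.

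\begin{cor}\label{sewing-cor}
Every consistent collection $(F_\tau)$ is the collection of expansions of a unique global section of $E$ on $\ov{\MM}$.
In particular, each $F_\tau$ converges near the origin in the plumbing coordinates.
\end{cor}

\begin{proof}
By Theorem \ref{level-thm}(i), it is enough to glue the given sections on the $\wh{\FF}_\Ga$ into a section on $\wh{\Si}_1$.
There is nothing to glue away from $\Si_0$. Near $C_\tau$, choose \'etale coordinates in which $\De$ is the union of the coordinate hyperplanes.
Then $\Si_1$ is the union of the coordinate axes. Let $J_1,\ldots,J_N$ be their ideals, and put $J=\bigcap J_i$.
Inspecting monomials, we see that $\bigcap_i J_i^{2m}\sub J^m\sub\bigcap_i J_i^m$ and that the sequence
$$0\to\OO\Big/\bigcap_i J_i^m\to\bigoplus_i\OO/J_i^m\to\bigoplus_{i<j}\OO/(J_i^m+J_j^m)$$
is exact. Each ring in the last term is an Artinian quotient of the completed local ring at $C_\tau$.
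The sections along the axes all have the expansion $F_\tau$, so they agree modulo $J_i^m+J_j^m$. Hence they glue uniquely for every $m$.
The resulting global section is unique because $\ov{\MM}$ is smooth and connected. Its pull-back to the plumbing polydisk is holomorphic,
which gives the convergence.
\end{proof}

\end{document}
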